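\documentclass[a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Cc}{C^\infty_{\rm c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Sing}{Sing}
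\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\bf Propagation of Singularities in Non-Lipschitz Media:\\
The Law and its Converse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how singularities propagate in media that are too rough to have
bicharacteristics. For symmetric hyperbolic systems
$S(x)\partial_tu+\sum A_j\partial_ju=0$ with merely continuous $S$, and for the
wave equation with bounded measurable speed, singularities of every Sobolev order
travel along curves whose velocity lies in the convex hull of the velocities
present in the wave front set. In acoustics, crystal optics and generic
anisotropic elasticity this is the only restriction: for every modulus of
continuity weaker than Lipschitz, a Baire generic medium realizes every closed
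characteristic set obeying this law as a Sobolev wave front set. There is a similar
converse for bounded measurable sound speeds. The converse fails for every
Lipschitz speed.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The subject of this paper is the propagation of singularities for linear
hyperbolic equations with non-differentiable coefficients. For smooth operators of
real principal type the answer has two halves. The wave front set of a solution is
a union of null bicharacteristics, and conversely a null bicharacteristic is, at
least locally, the wave front set of a solution (\cite{DH},
\cite[Section 26.1]{Ho}). Acoustic and elastic waves in the earth, however, travel
through media which are at best H\"older continuous and often discontinuous. There
the Hamilton vector field is not even a function.

The first half of the classical answer has been extended to coefficients of class
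$C^{1,1}$ and $C^r$, $r>1$, for a limited range of Sobolev orders
\cite{Bo,Tay,Sm,Ro}, and to $C^1$ metrics at the level of defect measures
\cite{BDL}. Further results exploit a special structure such as a boundary or a
conormal singularity \cite{MS,dHUV}. For H\"older coefficients, Castro and Zuazua
\cite{CZ} constructed media in which high frequency waves concentrate at a point.

A second line of research regularizes the coefficients and works in Colombeau
algebras \cite{HdH,GH}. Garetto, H\"ormann and Oberguggenberger \cite{GHO}
developed generalized Fourier integral operators for this purpose, and pointed out
in their Section 4 that propagation for non-differentiable coefficients was still
open in general. The subsequent theory treats slow scale regularizations \cite{GO}
and model problems with a jump \cite{DO}. We know of no earlier description, in
either setting, of the wave front sets that occur in general continuous or
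discontinuous media.

We give one. Of Hamilton's two equations, the one for the position survives in a
convexified form. If $W$ is the characteristic part of the wave front set of a
solution, then through every singular point passes a curve $x=\gamma(t)$,
$t\in\R$, with
\begin{equation}\label{law}
\gamma'(t)\in\conv\{\text{group velocities of $W$ over }(t,\gamma(t))\}.
\end{equation}
This holds for every continuous medium and every Sobolev order, including
$C^\infty$ (Theorem \ref{thA}). A version holds for every bounded measurable sound
speed (Theorem \ref{thA2}). Of the equation for the momentum, nothing survives. In
a generic medium of any class rougher than Lipschitz, \emph{every} closed
characteristic set satisfying \eqref{law} is the wave front set of a solution
(Theorems \ref{thB} and \ref{thB2}; for systems we need an algebraic condition on
the symbol). In one and the same medium, singularities can then stand still, follow
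an arbitrary subsonic curve, or turn from pressure waves into shear waves at any
prescribed point. The Lipschitz threshold is exact (Proposition \ref{lip}).

Several ideas are borrowed. The law is suggested by the conservation of energy
together with the localization principle for H-measures \cite{Ta,Ge,An}. Energy
methods and differential inclusions were used for smooth symmetric systems with
multiple characteristics by Ivrii \cite{Iv} and Wakabayashi \cite{Wa}. We construct
curves by the proximal aiming method of control theory \cite{CLSW}. The converse
rests on gratings of amplitude $\la^{-1}$ and frequency $\la$, which are small in
every H\"older norm and yet convert one wave mode completely into another. Their
physical model is Kogelnik's thick hologram \cite{Ko}, and we analyze them by
geometric optics \cite{La}. Ghisi and Gobbino \cite{GG} used Baire's theorem to
obtain loss of derivatives for time dependent speeds.

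The paper is organized as follows. Section 1 fixes the systems and the notions of
singularity. Section 2 proves the law and extends it to Colombeau solutions,
without slow scale or logarithmic hypotheses. In Section 3 we guide waves along
broken rays by gratings. Section 4 contains the converse, its consequences and its
limits.

\section{Basic notions: modes and wave front sets}

\subsection{Media and modes}
Let $n\ge2$ and write $z=(t,x)\in\R^{1+n}$. Let $A_1,\dots,A_n$ be constant real
symmetric $N\times N$ matrices such that $A(\xi)=\sum\xi_jA_j$ has constant
positive rank for $\xi\ne0$. A \emph{medium} is a measurable real symmetric matrix
function $S(x)$ on $\R^n$ with $C^{-1}\le S\le C$. We put
\[
L_S=S(x)\partial_t+A(\partial_x).
\]
For a positive definite matrix $M$, the \emph{slowness surface} and the set of
\emph{modes} are
\begin{align*}
\Sigma_M&=\{\eta\in\R^n:\det(A(\eta)-M)=0\},\\
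\cM_M&=\{(\eta,w)\in\R^n\times\R^N:(A(\eta)-M)w=0,\ \ip{Mw,w}=1\}.
\end{align*}
A mode describes the plane wave $we^{i\la(\eta\cdot x-t)}$. Its \emph{group
velocity} is $v(w)=(\ip{A_jw,w})_{j}$, and $\eta\cdot v(w)=1$. We call $\eta$
\emph{simple} if $\ker(A(\eta)-M)$ is a line. By the rank assumption, each
eigenvalue of $M^{-1}A(\eta)$ is zero or comparable in modulus to $|\eta|$. Hence
\begin{equation}\label{ell}
|w|\le C|(A(\eta)-M)w|\qquad\text{for large }|\eta|,
\end{equation}
and $\cM_M$ is compact.

\begin{example}\label{ex1}
The \emph{acoustic system} $\rho\,\partial_tp+\dv q=0$, $\partial_tq+\nabla p=0$,
with $\rho=c^{-2}$, is the first order form of $\partial_t^2p=c(x)^2\Delta p$. Here
$u=(p,q)$ and $S=\diag(\rho,I)$. The slowness surface is $|\eta|^2=\rho$, and
$v=\eta/|\eta|^2$. Maxwell's equations are also of our type, with $S$ made of the
permittivity and the permeability. So is elastodynamics in the variables velocity
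and stress, with $S=\diag(\rho I,\mathsf C^{-1})$, where $\rho$ is the density and
$\mathsf C$ the stiffness tensor.
\end{example}

If $h$, $\partial_th$ and $A(\partial_x)h$ are locally in $L^2$, then
\begin{equation}\label{energy}
\partial_t\ip{Sh,h}+\sum\partial_j\ip{A_jh,h}=2\re\ip{L_Sh,h}.
\end{equation}
The operator $S^{-1}A(\partial_x)$ is skew-adjoint for the energy
$\int\ip{Sg,g}\,dx$, so the Cauchy problem is well posed in $L^2(\R^n)$. If
$S_k\to S$ in $L^1_{\rm loc}$ with uniform upper and lower bounds, the solutions
with a fixed datum converge in $L^2(\R^n)$, locally uniformly in $t$. Indeed, for
a datum in $\Cc$ the difference is at most $C\int\|(S_k-S)\partial_tu\|\,dt$, and
such data are dense. Norms without a subscript are $L^2$ norms.

\subsection{Wave front sets}
Let $s\in\R\cup\{\infty\}$. We say that $u\in\cH^s$ near $z$ if
$\chi u\in H^s(\R;L^2(\R^n))$ for some $\chi\in\Cc$ with $\chi(z)\ne0$. The set
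where this fails is $\Sing^su$. A \emph{solution} is a distribution on $\R^{1+n}$
which near each point is in $\cH^r$ for some $r\in\R$, so that $Su$ is defined, and
which satisfies $L_Su=0$.

We use the slowness $\eta=-\xi/\tau$ as coordinate for the direction of a covector
$(\tau,\xi)$. Let $\cP=\R^{1+n}\times\R^n$, with projection $\pi$ to $\R^{1+n}$.
By $\WF^s(u)\subseteq\cP$ we mean the closed set of all $(z,\eta)$ such that one
of $(z,\pm(-1,\eta))$ lies in the usual $H^s$ wave front set of $u$ (the $C^\infty$
wave front set if $s=\infty$). Covectors with $\tau=0$ are thus left aside. They
carry the static modes and the singularities of the coefficients themselves.
Clearly $\pi(\WF^s(u))\subseteq\Sing^su$.

For $b\in\Cc(\R^n)$ let $b(D)$ be the Fourier multiplier $b(-\xi/\tau)$. For
$a=\chi\otimes b$ with $\chi\in\Cc(\R^{1+n})$ one has the standard implications
\begin{equation}\label{test}
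\WF^s(u)\cap\supp a=\emptyset\ \Longrightarrow\ b(D)\chi u\in H^s\
\Longrightarrow\ a=0\text{ on }\WF^s(u).
\end{equation}
The middle condition is equivalent to $b(D)\chi u\in H^s(\R;L^2)$.

\subsection{Admissible sets}
For a continuous medium let $\Sigma(S)=\{(t,x,\eta):\eta\in\Sigma_{S(x)}\}$.

\begin{definition}
For a closed set $W\subseteq\Sigma(S)$ put
\[
F_W(z)=\conv\{v(w):(\eta,w)\in\cM_{S(x)},\ (z,\eta)\in W\}.
\]
A \emph{$W$-curve} is a Lipschitz map $\gamma:\R\to\R^n$ with
$\gamma'(t)\in F_W(t,\gamma(t))$ for almost all $t$. We call $W$
\emph{admissible} if every point of $\pi(W)$ lies on the graph of a $W$-curve.
\end{definition}

The multifunction $F_W$ is bounded and has closed graph and convex values. Any
multifunction $F$ with these three properties, from a metric space to $\R^n$, obeys
the \emph{closure principle} \cite[Section 1.4]{AC}: if Lipschitz curves $\gamma_k$
converge locally uniformly to $\gamma$, and for almost all $t$ we have
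$\gamma_k'(t)\in F(z_k(t))$ with $z_k(t)\to z(t)$, then $\gamma'(t)\in F(z(t))$ for
almost all $t$.

\section{The propagation law}

\begin{theorem}\label{thA}
Let $S$ be a continuous medium, $u$ a solution and $s\in\R\cup\{\infty\}$. Then
$W=\WF^s(u)\cap\Sigma(S)$ is admissible, and $\pi(W)=\Sing^su$.
\end{theorem}

A measurable sound speed has no well defined characteristic set, but the expression
$\eta/|\eta|^2$ for the velocity still makes sense. Let $P$ be the closure of
$\{(z,\eta/|\eta|^2):(z,\eta)\in\WF^s(u)\}$ in
$\R^{1+n}\times(\R^n\cup\{\infty\})$, with fibres $P_z$. Put
\begin{equation}\label{Finf}
F(z)=\{v\in\conv P_z:|v|\le\|c\|_\infty\},
\end{equation}
where $\conv P_z=\R^n$ if $\infty\in P_z$. This multifunction also has closed
graph.

\begin{theorem}\label{thA2}
Let $u$ solve the acoustic system with $c,c^{-1}\in L^\infty(\R^n)$, and let
$s\in\R\cup\{\infty\}$. Then $\Sing^su$ is a union of graphs of Lipschitz curves
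$\gamma:\R\to\R^n$ with $\gamma'(t)\in F(t,\gamma(t))$ for almost all $t$.
\end{theorem}

We prove both theorems together, writing $F=F_W$ in the first case. Two lemmas are
needed. Let $\|\cdot\|_{-1}$ be the norm of $H^{-1}(\R;L^2)$.

\begin{lemma}\label{coer}
Let $\theta=(\theta_0,\theta')\in\R^{1+n}$ satisfy $\theta_0+\theta'\cdot v>0$ for
all $v\in F(z_0)$. There are a bounded open neighborhood $U$ of $z_0$ and
$b\in\Cc(\R^n)$, with $\overline U\times\supp b$ disjoint from $\WF^s(u)$, such
that
\begin{equation}\label{coerc}
C^{-1}\|g\|^2\le\int\ip{(\theta_0S+A(\theta'))g,g}\,dz
+C\big(\|b(D)g\|^2+\|L_Sg\|_{-1}^2+\|g\|_{-1}^2\big)
\end{equation}
for all $g\in L^2$ supported in $U$ with $L_Sg\in L^2$.
\end{lemma}

\begin{proof}
\emph{Continuous media.} Put $M=S(x_0)$ and $Q=\theta_0M+A(\theta')$. The set of
$\eta\in\Sigma_M$ for which $Q$ is not positive definite on $\ker(A(\eta)-M)$ is
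compact. By hypothesis it misses the fibre of $\WF^s(u)$ over $z_0$. Choose $b$
equal to $1$ on this set and supported off that fibre. By compactness and
\eqref{ell},
\[
C^{-1}|w|^2\le\ip{Qw,w}+C|(A(\eta)-M)w|^2+C|b(\eta)w|^2
\qquad(\eta\in\R^n,\ w\in\C^N).
\]
Insert $w=\hat g(\tau,\xi)$, $\eta=-\xi/\tau$, and integrate over $|\tau|\ge1$.
Since
\[
(A(\eta)-M)\hat g=i\tau^{-1}\widehat{L_Sg}+\big((S-M)g\big)^\wedge,
\]
and the region $|\tau|<1$ contributes $O(\|g\|_{-1}^2)$ to $\|g\|^2$ and to
$\int\ip{Qg,g}$, we get \eqref{coerc} up to an error $C\sup_U|S-M|\,\|g\|^2$. This
is absorbed when $U$ is small.

\emph{Measurable sound speed.} If $\infty\in P_{z_0}$, then
$\theta_0>\|c\|_\infty|\theta'|$, so $\theta_0S+A(\theta')$ is uniformly positive
definite and we take $b=0$. Otherwise $P_{z_0}$ is compact in $\R^n$, and we may
assume that $\theta_0+\theta'\cdot v>0$ on all of $P_{z_0}$. To see this, let
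$C_1,C_2$ be the closed convex cones generated by
$\{1\}\times\{|v|\le\|c\|_\infty\}$ and $\{1\}\times P_{z_0}$. Then $\theta$ is
interior to the dual cone $(C_1\cap C_2)^*=\overline{C_1^*+C_2^*}$, so it is a sum
of interior points of $C_1^*$ and $C_2^*$. The first summand contributes a
nonnegative term to \eqref{coerc} and can be dropped.

Thus there is $\kappa>0$ such that
$\theta_0|\eta|^2+\theta'\cdot\eta>\kappa(1+|\eta|^2)$ on the fibre of $\WF^s(u)$
over $z_0$. Given $R\ge1$, choose $b$ supported off this fibre and equal to $1$
where $|\eta|\le R$ and the inequality fails. Let $g=(p,q)$. With the unitary
Fourier transform, the integral in \eqref{coerc} is the integral of
\[
e=\theta_0\big(\re(\widehat{\rho p}\,\overline{\hat p})+|\hat q|^2\big)
+2\re(\theta'\cdot\hat q\,\overline{\hat p}).
\]
For $|\tau|\ge1$ put $r=|\widehat{L_Sg}|/|\tau|$. Then
$|\widehat{\rho p}-\eta\cdot\hat q|\le r$ and $|\hat q-\eta\hat p|\le r$. Where
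$|\eta|\le R$, it follows that $e=2(\theta_0|\eta|^2+\theta'\cdot\eta)|\hat p|^2$
and $|\hat g|^2=(1+|\eta|^2)|\hat p|^2$, up to $O_R(r|\hat g|+r^2)$. Hence there
\[
2\kappa|\hat g|^2\le e+C_R\big(|b\hat g|^2+r|\hat g|+r^2\big).
\]
Where $|\eta|>R$, the first relation bounds the component of $\hat q$ along
$\eta$, and the second bounds the other components and $\hat p$. This gives
$|\hat g|\le C(R^{-1}|\widehat{\rho p}|+r)$. So the integral of $|\hat g|^2+|e|$
over this region is at most $C\|g\|(R^{-1}\|g\|+\|L_Sg\|_{-1})$. Over $|\tau|<1$
it is at most $C\|g\|\,\|g\|_{-1}$. A large $R$ and Young's inequality give
\eqref{coerc}.
\end{proof}

\begin{lemma}\label{reg}
In each of the following cases $u\in\cH^s$ near $z_0$:
\begin{itemize}
\item[(i)] $F(z_0)=\emptyset$;
\item[(ii)] $z_0$ lies on the boundary of an open ball $\mathcal B$ with centre
$z_1$ which misses $\Sing^su$, and $(z_0-z_1)\cdot(1,v)\ne0$ for all
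$v\in F(z_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda^\sigma$ be convolution in $t$ with the kernel of
$\ip{D_t}^\sigma$, smoothly cut off outside a neighborhood of $0$, and let $J_\eps$
be a mollifier in $t$. These operators commute with $L_S$. So for real
$\sigma\le s$ the function $u_\eps=J_\eps\Lambda^\sigma u$ is a solution which is
smooth in $t$. By pseudolocality and ellipticity of $\Lambda^\sigma$, the family
$u_\eps$ is bounded in $L^2$ near a point exactly when $u\in\cH^\sigma$ there. It
is locally bounded in $\|\cdot\|_{-1}$ where $u\in\cH^{\sigma-1}$.

For $U,b$ as in Lemma \ref{coer} and $\chi\in\Cc(U)$, the norms
$\|b(D)\chi u_\eps\|$ are bounded too. Indeed, take $\chi_1,b_1$ equal to $1$ near
the supports of $\chi,b$, with $\chi_1\otimes b_1$ supported off $\WF^s(u)$. By
pseudolocality we may replace $u$ by $\chi_1u$. Now $b_1(D)\chi_1u\in H^s$, the
multiplier $b_1(D)$ commutes with $J_\eps\Lambda^\sigma$, and
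$b(D)\chi(1-b_1(D))$ is smoothing.

(i) Apply Lemma \ref{coer} with $\theta=0$ and $g=\chi u_\eps$. It shows that
$u\in\cH^{\sigma-1}$ in $U$ implies $u\in\cH^\sigma$ in $U$. Iterate.

(ii) As $F(z_0)$ is convex, Lemma \ref{coer} applies to one of
$\theta=\pm d\phi(z_0)$, where
\[
\phi(z)=|z-z_1|^2-|z_0-z_1|^2+|z-z_0|^2 .
\]
After shrinking $U$ we may replace $\theta$ by $\pm d\phi(z)$ in \eqref{coerc}.
Take $\zeta\in\Cc(U)$ with $\zeta=1$ for $|z-z_0|\le r$, and
$0<\delta_0<r^2$. All points with $\phi\le\delta_0$ and $|z-z_0|\ge r$ lie in
$\mathcal B$. Suppose that $u\in\cH^{\sigma-1}$ in $\Omega=\{\phi<\delta_0\}$, as
is true for very negative $\sigma$.

For $\delta<\delta_0$ let $\psi(y)=e^{-1/(\delta-y)}$ if $y<\delta$ and
$\psi(y)=0$ otherwise, and let $G(y)=\int_y^\infty\psi^2$. Put $h=\zeta u_\eps$ and
$g=\psi(\phi)h$. Multiplying \eqref{energy} by $G(\phi)$ and integrating gives
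\[
\int\ip{(\partial_t\phi\,S+A(\nabla\phi))g,g}\,dz
=2\re\int G(\phi)\ip{L_Sh,h}\,dz .
\]
The right side involves only the values of $u_\eps$ on a compact subset of
$\mathcal B$, so it is bounded. The other terms on the right of \eqref{coerc} are
bounded by the remarks above. Hence $\|g\|$ is bounded. Letting
$\delta\uparrow\delta_0$ we find $u\in\cH^\sigma$ in $\Omega$. Iterate. Since $U$
and $\Omega$ do not depend on $\sigma$, this covers $s=\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thA} and \ref{thA2}]
Let $K=\Sing^su$. By Lemma \ref{reg}(i), $F(z)\ne\emptyset$ exactly for $z\in K$.
If $\bar z$ is a point of $K$ nearest to $z$, part (ii) provides $v\in F(\bar z)$
with $(z-\bar z)\cdot(1,v)=0$. Starting at $z^0\in K$, put
$z^{i+1}=z^i+h(1,v^i)$, with $v^i$ so chosen for $z^i$. Then
\[
\operatorname{dist}(z^{i+1},K)^2\le\operatorname{dist}(z^i,K)^2+Ch^2 .
\]
On bounded time intervals the resulting polygons stay within $O(|h|^{1/2})$ of $K$.
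Do this for both signs of $h$ and let $h\to0$. By the Arzel\`a--Ascoli theorem and
the closure principle, a subsequence converges to the required curve through $z^0$.
\end{proof}

The estimates use no derivative of $S$, so they are uniform under regularization.
For the Colombeau algebra $\G$ see \cite{GH,GHO}. A covector is outside the
$\G^\infty$-wave front set of $u=[(u_\eps)_\eps]$ if, for a cutoff $\chi$ at its
base point and a fixed $N_0$, the functions $\eps^{N_0}\widehat{\chi u_\eps}$
decrease rapidly in a cone around it, uniformly as $\eps\to0$. We regard this wave
front set as a subset of $\cP$, as before.

\begin{corollary}
Let $(S_\eps)_\eps$ be a moderate net of smooth media converging locally uniformly
to a medium $S$. If $u\in\G(\R^{1+n})^N$ solves
$[(S_\eps)_\eps]\,\partial_tu+A(\partial_x)u=0$, then
$\WF_{\G^\infty}(u)\cap\Sigma(S)$ is admissible.
\end{corollary}

\begin{proof}
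Lemma \ref{coer} holds for $S_\eps$ and $\WF_{\G^\infty}(u)$, uniformly for small
$\eps$. Let $K$ be the complement of the set of points near which
$\|\partial_t^ku_\eps\|=O(\eps^{-N_0})$ for all $k$, with $N_0$ independent of $k$.
It contains the projection of $\WF_{\G^\infty}(u)$. Repeat the proof of Lemma
\ref{reg} with $\eps^{N_0}\partial_t^ku_\eps$ in place of
$J_\eps\Lambda^\sigma u$, by induction on $k\ge0$. These nets solve the equation up
to negligible errors. One $N_0$ suffices for the case $k=0$, for all terms
$b(D)\chi\partial_t^ku_\eps$, and for the compact set
$\supp d\zeta\cap\{\phi\le\delta_0\}\subseteq\mathcal B$. The construction of the
curves is unchanged.
\end{proof}

\section{Broken rays and mode conversion}

\subsection{Compatible modes}
Let $E$ be a linear space of real symmetric matrices, representing the material
parameters that may vary. Let $\cS$ be a relatively open set of positive definite
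matrices in an affine space $M_*+E$, with $M_*\in\cS$. For every $M\in\cS$ we
assume:
\begin{itemize}
\item[(T)] if $w,w'$ are nonzero real vectors in the same space
$\ker(A(\eta)-M)$, then $\ip{A_jw,w'}\ne0$ for some $j$;
\item[(C)] for a dense set of pairs of simple modes $(\eta_1,w_1),(\eta_2,w_2)$
there is $B\in E$ with $\ip{Bw_1,w_2}\ne0$.
\end{itemize}
Condition (T) is open in $M$ and automatic at simple points. For $n=3$ it holds at
a double point if the forms $\ip{A(\theta)\cdot,\cdot}$, $\theta\in\R^3$, give all
symmetric forms on the kernel, that is, if the point is conical.

\begin{example}\label{ex2}
In acoustics and in planar isotropic elasticity all modes are simple, and
variations of $\rho$ alone give (C). For Maxwell's equations with unit permeability
let $\cS$ consist of the permittivities with three distinct eigenvalues. The only
multiple points are then the four conical points of Fresnel's surface.

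In three-dimensional elasticity, (T) holds on an open set of full measure. Indeed,
let $\Gamma(\eta)_{ik}=\sum\mathsf C_{ijkl}\eta_j\eta_l$. Taking velocity
components identifies our kernel with $\ker(\Gamma(\eta)-\rho)$ and the form of
$A(\theta)$ with that of $\theta\cdot\nabla\Gamma(\eta)$. For $\eta\ne0$ the map
$\mathsf C\mapsto\Gamma(\eta)$ is a submersion. So for almost all $\mathsf C$ the
map $\Gamma$ is transversal to the manifolds of matrices with a double or triple
eigenvalue, whose codimensions are $2$ and $5$. Then all multiple points are
conical.

In the last two cases (C) holds for all pairs. If $\sigma_1,\sigma_2\ne0$ are the
electric or stress components, take $B=\sigma_1\sigma_2^T+\sigma_2\sigma_1^T$ in
that block.
\end{example}

\begin{definition}
Two simple modes $(\eta_1,w_1),(\eta_2,w_2)\in\cM_M$ are \emph{compatible} if
\begin{itemize}
\item[(a)] $v(w_1)$ and $v(w_2)$ are linearly independent,
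\item[(b)] $2\eta_1-\eta_2$ and $2\eta_2-\eta_1$ are not in $\Sigma_M$,
\item[(c)] $\ip{Bw_1,w_2}\ne0$ for some $B\in E$.
\end{itemize}
A mode is \emph{good} if it is compatible with some mode.
\end{definition}

Near a simple point, $\Sigma_M$ is a level set of a simple eigenvalue of
$M^{-1}A(\eta)$, whose gradient is $v(w)\ne0$. So being compatible and being good
are stable under small changes of $M$ and of the modes.

\begin{lemma}\label{modes}
Assume {\rm(T)} and {\rm(C)}.
\begin{itemize}
\item[(i)] $\cM_M$ is a manifold, and $M\mapsto\cM_M$ is locally Lipschitz on
$\cS$ for the Hausdorff distance.
\item[(ii)] Good modes are dense in $\cM_M$.
\item[(iii)] Any two good modes are the ends of a sequence of four modes in which
neighbors are compatible.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $(w',\mu)$ annihilates the range of the differential in $(\eta,w)$
of the equations defining $\cM_M$. Then $(A(\eta)-M)w'+2\mu Mw=0$ and
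$\ip{A_jw,w'}=0$ for all $j$. Pairing with $w$ gives $\mu=0$, and then (T) gives
$w'=0$. Now use the implicit function theorem and compactness.

(ii), (iii) We first show that simple modes are dense. Let $(\eta,w)$ be a mode
whose kernel $K$ has dimension $d\ge2$. Give $K$ the inner product
$\ip{M\cdot,\cdot}$, and let $\cQ$ be the space of self-adjoint operators on $K$
defined by the forms of $A(\theta)$, $\theta\in\R^n$. It contains the identity, and
(T) says that $\cQ w'=K$ for all $w'\ne0$. So $\cQ$ contains a non-scalar operator.
Subtracting an eigenvalue, we get a nonzero element which kills some $w'\ne0$.
Hence $\dim\cQ>d$.

Therefore some $\theta$ defines an operator $Q\ne0$ with $Qw=0$. Then $A(\theta)w$
is in the range of $A(\eta)-M$, so there is a curve in $\cM_M$ through $(\eta,w)$
with $\eta(r)=\eta+r\theta+o(r)$. The $d$ eigenvalues of $M^{-1}A(\eta(r))$ near
$1$ are $1+rq_i+o(r)$, where the $q_i$ are the eigenvalues of $Q$. So the kernel
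has dimension less than $d$ for small $r\ne0$. Induction on $d$ proves the density.

The simple part of $\Sigma_M$ has no flat piece, since otherwise the polynomial
$\det(A(\eta)-M)$ would vanish on a hyperplane, contrary to compactness. As $v$ is
normal to $\Sigma_M$, (a) holds on an open dense set of simple pairs. On that set
$2\eta_1-\eta_2$ and $2\eta_2-\eta_1$ are submersions to $\R^n$, so (b) also holds
on an open dense set. By (C), compatible pairs are open and dense among simple
pairs. This gives (ii). For (iii), choose a compatible pair in the product of the
two open sets of modes compatible with the given ones.
\end{proof}

\subsection{Broken rays}
On an open set where $S$ is smooth, a \emph{branch} is a smooth pair $(\varphi,w)$
such that $(\nabla\varphi(x),w(x))$ is a simple mode of $S(x)$. Its velocity field
$v=v(w(x))$ satisfies $v\cdot\nabla\varphi=1$. By Hamilton--Jacobi theory, every
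simple mode at a point extends to a branch near that point. The radius and the
bounds are uniform on compact sets of simple modes.

\begin{definition}
A \emph{broken ray} is a continuous curve $y:[t_0,t_m]\to\R^n$, with times
$t_0<\dots<t_m$ and branches $(\varphi_j,w_j)$ defined near the legs
$y([t_{j-1},t_j])$, such that
\begin{itemize}
\item[(i)] $y'=v_j(y)$ on the $j$-th leg;
\item[(ii)] at each vertex $y_j=y(t_j)$, $0<j<m$, the modes of the branches $j$ and
$j+1$ are compatible;
\item[(iii)] each vertex is visited only once.
\end{itemize}
Its \emph{lift} is $(t,y(t),\eta(t))\in\cP$, where $(\eta(t),w(t))$ is the mode of
the current branch at $y(t)$.
\end{definition}

Condition (iii) will keep the wave from returning to a grating. It can always be
arranged.

\begin{lemma}\label{genpos}
Let $y$ satisfy {\rm(i)} and {\rm(ii)}, with legs of duration zero allowed. For
almost all positive durations $(d_1,\dots,d_m)$ near the given ones, the curve
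which starts at $y(t_0)$ and follows the same fields is a broken ray.
\end{lemma}

\begin{proof}
Condition (ii) is stable. Each leg is injective because $\varphi_j$ increases along
it, so the legs $i$ and $i+1$ meet $y_i$ only at time $t_i$. Let $\Phi_j^r$ be the
flow of $v_j$. For fixed $d_1,\dots,d_{j-2}$, the map
\[
\Psi_j(d_{j-1},r)=\Phi_j^r\,\Phi_{j-1}^{d_{j-1}}(y_{j-2})
\]
is an immersion, by (a). If $j\ge i+2$, then $y_i$ does not depend on $d_{j-1}$ and
$\Psi_j^{-1}(y_i)$ is discrete. So the $j$-th leg contains $y_i$ for at most
countably many $d_{j-1}$. If $j<i$, the $j$-th leg lies on a smooth arc independent
of $(d_{i-1},d_i)$, and $y_i=\Psi_i(d_{i-1},d_i)$ is on this arc only for a null
set of such pairs. Apply Fubini's theorem.
\end{proof}

\subsection{Gratings}
Fix $\beta\in\Cc((\frac12,2))$ with $\beta=1$ near $1$. We denote by $u[S,\la,g]$
the result of applying $\beta(-D_t/\la)$ to the solution with datum
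$g\in L^2(\R^n)$ at $t=0$. It is again a solution. For real $a=\chi\otimes b$ and a
broken ray $y$ put
\[
\|u\|_a=\|b(D)\chi u\|,\qquad
I_a(y)=\int a(t,y(t),\eta(t))^2\,|w(t)|^2\,dt .
\]

\begin{proposition}\label{grating}
Let $y$ be a broken ray of the medium $S$. Let $\eps>0$, and let finitely many
$a=\chi\otimes b$ supported in $t_0<t<t_m$ be given. Then for large $\la$ there are
$G_\la\in\Cc(\R^n;E)$, supported in any prescribed neighborhood of the vertices,
and $g_\la\in L^2$, such that
\[
\sup|G_\la|=O(\la^{-1}),\qquad\sup|\nabla G_\la|=O(1),\qquad\|g_\la\|=O(1),
\]
and $u=u[S+G_\la,\la,g_\la]$ satisfies
$\big|\,\|u\|_a^2-I_a(y)\big|<\eps$ for each of the given $a$.
\end{proposition}

\begin{proof}
The construction depends on a beam width $r$ and a grating thickness $\ell$. We
shall let first $\la\to\infty$, then $\ell\to0$, then $r\to0$.

\emph{Amplitudes.} For a branch and a scalar function $\alpha(t,x)$,
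\begin{equation}\label{transport}
\ip{L_S(\alpha w),w}=\partial_t\alpha+v\cdot\nabla\alpha+\tfrac12\alpha\dv v .
\end{equation}
We take real $\alpha_j$ which make this vanish, supported in thin tubes around the
graphs of the slightly prolonged legs. Let $\alpha_1(t_0,\cdot)$ be smooth, of norm
$1$, and supported within distance $r$ of $y(t_0)$. The others are defined
successively at the vertices.

Consider a vertex $y_j$, and label the incoming and outgoing branches $-$ and $+$.
By (a) there is a unit vector $\nu$ with $f_\pm:=\nu\cdot v_\pm>0$ near $y_j$. Put
$x_\nu=\nu\cdot(x-y_j)$, and determine $\alpha_+$ by
\begin{equation}\label{match}
\sqrt{f_+}\,\alpha_+=\sqrt{f_-}\,\alpha_-\qquad
\text{on }x_\nu=0,\text{ near }(t_j,y_j).
\end{equation}
We have $\partial_t\alpha_\pm^2+\dv(\alpha_\pm^2v_\pm)=0$, and \eqref{match}
equates the fluxes through $x_\nu=0$. Thus every $\alpha_j(t,\cdot)$ has norm $1$.
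The tubes have width $O(r)$.

\emph{The wave and the grating.} Choose short disjoint open intervals $J_j$ around
the $t_j$, $0<j<m$. Outside them put
$u^\sharp=\alpha_jw_je^{i\la(\varphi_j-t)}$ on the $j$-th leg. Let $\vartheta$ be
smooth, equal to $0$ on $(-\infty,-1]$ and to $\pi/2$ on $[1,\infty)$. For
$t\in J_j$ put
\[
u^\sharp=\cos\vartheta\;\alpha_-w_-e^{i\la(\varphi_--t)}
+\sin\vartheta\;\alpha_+w_+e^{i\la(\varphi_+-t)} .
\]
Here and below, $\vartheta$ and $\vartheta'$ are evaluated at $x_\nu/\ell$. For
small $r$ and $\ell$ the definitions fit together smoothly, and $u^\sharp(t,\cdot)$
is supported within $O(r+\ell)$ of $y(t)$.

By (iii) there is a cutoff $\zeta_j(x)$, equal to $1$ near $y_j$, with support so
small that $y(t)\in\supp\zeta_j$ only for $t\in J_j$. Take $B$ from (c). Let
$G_\la$ be the sum over the vertices of
\[
\frac2{\la\ell}\,\zeta_j\,\vartheta'\,\mu\,
\sin\big(\la(\varphi_+-\varphi_-)\big)\,B,\qquad
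\mu=\frac{\sqrt{f_-f_+}}{\ip{Bw_-,w_+}} .
\]
For fixed $\ell$ it obeys the stated bounds. If $r$ and $\ell$ are small, the
$j$-th term meets $\supp u^\sharp$ only for $t\in J_j$, and for these times
$\zeta_j=1$ on $\supp u^\sharp\cap\{|x_\nu|\le\ell\}$.

\emph{The error.} The terms of order $\la$ in $L_Su^\sharp$ vanish. Moreover, for
$t\in J_j$,
\[
G_\la\partial_tu^\sharp=-\ell^{-1}\vartheta'\mu
\big(e^{i\la(\varphi_+-\varphi_-)}-e^{-i\la(\varphi_+-\varphi_-)}\big)Bu^\sharp
+O_{r,\ell}(\la^{-1}).
\]
Hence $L_{S+G_\la}u^\sharp=\sum_\Phi h_\Phi e^{i\la(\Phi-t)}+O_{r,\ell}(\la^{-1})$,
with four phases $\Phi$ and amplitudes $h_\Phi$ independent of $\la$. Two of the
phases are $2\varphi_+-\varphi_-$ and $2\varphi_--\varphi_+$. For them
$A(\nabla\Phi)-S$ is invertible on $\supp h_\Phi$, by (b). The other two have the
amplitudes
\begin{align*}
h_{\varphi_-}&=\cos\vartheta\,L_S(\alpha_-w_-)
-\ell^{-1}\vartheta'\sin\vartheta\,\big(\alpha_-A(\nu)w_--\mu\alpha_+Bw_+\big),\\
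h_{\varphi_+}&=\sin\vartheta\,L_S(\alpha_+w_+)
+\ell^{-1}\vartheta'\cos\vartheta\,\big(\alpha_+A(\nu)w_+-\mu\alpha_-Bw_-\big).
\end{align*}
By \eqref{transport} and the choice of $\mu$,
\[
|\ip{h_{\varphi_\pm},w_\pm}|\le\ell^{-1}|\vartheta'|\sqrt{f_\pm}\;
\big|\sqrt{f_+}\,\alpha_+-\sqrt{f_-}\,\alpha_-\big| .
\]
The right side is supported in $|x_\nu|\le\ell$. By \eqref{match} it is bounded
uniformly in $\ell$, so its $L^2$ norm is $O_r(\ell^{1/2})$. The part of
$h_{\varphi_\pm}$ orthogonal to $w_\pm$ is in the range of the symmetric matrix
$A(\nabla\varphi_\pm)-S$, which has constant rank.

So for every $\Phi$ there is a smooth $k_\Phi$ with
$h_\Phi=(A(\nabla\Phi)-S)k_\Phi+O_r(\ell^{1/2})$ in $L^2$. We take $k_\Phi$
orthogonal to the kernel. The same formula applies outside the intervals $J_j$,
with one phase and no error. Then
$u^\flat=u^\sharp-(i\la)^{-1}\sum k_\Phi e^{i\la(\Phi-t)}$ satisfies
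\[
\|L_{S+G_\la}u^\flat\|_{L^2([t_0,t_m]\times\R^n)}
\le C_r\ell^{1/2}+C_{r,\ell}\la^{-1}.
\]
Let $\tilde u$ be the exact solution for $S+G_\la$ which equals $u^\flat$ at
$t=t_0$, and let $g_\la=\tilde u(0)$. By the energy estimate,
$\|\tilde u(t)-u^\sharp(t)\|$ obeys a bound of the same form on $[t_0,t_m]$.

\emph{The limits.} The family $\tilde u$ is bounded in $L^\infty(\R;L^2)$, the
kernel of $\beta(-D_t/\la)$ concentrates at $0$, and $u^\sharp$ has time frequency
$-\la$. Therefore, for each given $\chi$,
\[
\limsup_{\la\to\infty}\|\chi(u-u^\sharp)\|\le C_r\ell^{1/2}.
\]
As $\la\to\infty$, the operator $b(D)$ acts on each term of $\chi u^\sharp$ as
multiplication by $b(\nabla\varphi_j)$, up to $o(1)$ in $L^2$. The two terms at a
vertex become orthogonal, because $\nabla\varphi_-\ne\nabla\varphi_+$. Finally
$\alpha_j(t,\cdot)^2$ tends to the Dirac measure at $y(t)$ for
$t_{j-1}<t<t_j$. Hence $\|u\|_a^2\to I_a(y)$ in the iterated limit. It remains to
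fix $r$, and then $\ell$, small enough.
\end{proof}

\section{The wave front sets of a generic medium}

Let $\omega:(0,\infty)\to(0,\infty)$ be nondecreasing, with $r/\omega(r)\to0$ as
$r\to0$. Examples are $\omega=1$, $\omega=r^\alpha$ with $0<\alpha<1$, and moduli
equal to $r\log\log(1/r)$ for small $r$. Let $X_\omega$ be the set of media
$S:\R^n\to\cS$ such that $S-M_*$ is in the closure of $\Cc(\R^n;E)$ for the norm
\[
\|f\|_\omega=\sup|f|+\sup_{x\ne y}\frac{|f(x)-f(y)|}{\omega(|x-y|)} .
\]
It is an open subset of an affine Banach space, so residual subsets are dense.

\begin{theorem}\label{thB}
Assume {\rm(T)} and {\rm(C)}. For every $S$ in a residual subset of $X_\omega$,
every $s\in\R$ and every closed $W\subseteq\Sigma(S)$, the following are
equivalent:
\begin{itemize}
\item[(i)] $W$ is admissible;
\item[(ii)] $W=\WF^s(u)$ for some real solution $u$;
\item[(iii)] $W=\WF^s(u)\cap\Sigma(S)$ for some solution $u$.
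\end{itemize}
If $s>0$, the solution can be taken to have finite energy.
\end{theorem}

For discontinuous acoustic media, fix $0<\rho_1<\rho_2$. Let $X_\infty$ be the set
of measurable $\rho:\R^n\to[\rho_1,\rho_2]$, with the completely metrizable
topology of $L^1_{\rm loc}$. The characteristic set is replaced by
$\Sigma_\infty=\{(z,\eta):\rho_1\le|\eta|^2\le\rho_2\}$. For closed
$W\subseteq\Sigma_\infty$ we define $W$-curves and admissibility by means of
$F_W(z)=\conv\{\eta/|\eta|^2:(z,\eta)\in W\}$.

\begin{theorem}\label{thB2}
For every $\rho$ in a residual subset of $X_\infty$ and every $s\in\R$, a closed
set $W\subseteq\Sigma_\infty$ equals $\WF^s(u)$ for some solution of the acoustic
system if and only if it is admissible.
\end{theorem}

The proofs need one more lemma, which replaces a curve with convexified velocities
by a broken ray.

\begin{lemma}\label{shadow}
Let $S\in X_\omega$ be smooth. Let $O\subseteq\cP$ be open, $Z\subseteq O$ compact,
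and $\gamma$ a $(\Sigma(S)\setminus O)$-curve. Suppose that $a_0=\chi\otimes b$ is
nonzero at a point $(t_*,\gamma(t_*),\eta_*)\in\Sigma(S)\setminus O$, and let
$T>|t_*|$. Then there is $\delta>0$ such that for every $\eps>0$ some broken ray
$y$, defined at least on $[-T,T]$, has $I_{a_0}(y)\ge\delta$ and a lift which
spends time at most $\eps$ in $Z$.
\end{lemma}

\begin{proof}
We work in $|t|\le T+2$ and within distance $1$ of $\gamma$. Let $\sigma>0$ be
small. By Lemma \ref{modes} and compactness, there is a compact set $\mathcal K$ of
triples $(x,\eta,w)$, with $(\eta,w)$ good for $S(x)$, which is $\sigma$-dense in
$\cM_{S(x)}$ for each $x$ concerned. Choose $h\le\sigma^2$ so small that, along the
branch through any element of $\mathcal K$, the mode stays good and changes by at
most $\sigma$ during time $h$. The constants below do not depend on $\sigma$ or
$h$.

At time $t_*$ start at $\gamma(t_*)$ with a good mode whose slowness is within
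$\sigma$ of $\eta_*$ and at which $a_0\ne0$. We include this mode in $\mathcal K$,
and follow its branch for time $h$.

Suppose that $y$ is constructed up to time $t$, and put $e=\gamma(t)-y(t)$. There
is $t'\in[t,t+h]$ at which the inclusion for $\gamma$ holds and
$h\,e\cdot\gamma'(t')\ge e\cdot(\gamma(t+h)-\gamma(t))$. Hence there is
$(\eta,w)\in\cM_{S(\gamma(t'))}$ with
\[
(t',\gamma(t'),\eta)\notin O,\qquad
h\,e\cdot v(w)\ge e\cdot(\gamma(t+h)-\gamma(t)).
\]
By Lemma \ref{modes}(i), some mode in $\mathcal K$ over $y(t)$ is within
$C(|e|+\sigma)$ of $(\eta,w)$. Follow its branch for time $h$. The displacement is
$hv(w)+O(h(|e|+\sigma))$, so the new error $e'$ satisfies
\[
|e'|^2\le|e|^2+Ch|e|(|e|+\sigma)+Ch^2\le(1+Ch)|e|^2+Ch\sigma^2 .
\]
Proceed in the same way backwards from $t_*$. By Gronwall's inequality,
$|e|\le C\sigma$ for $|t|\le T+1$. So the lift stays within $C\sigma$ of
$\cP\setminus O$, and for small $\sigma$ it has positive distance from $Z$.

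Now fix $\sigma$ and $h$, and let $2\delta>0$ be the contribution of the first
constructed leg to $I_{a_0}$. At every corner two good modes meet. By Lemma
\ref{modes}(iii) we can insert two legs of duration zero there, so that all
transitions are compatible. Apply Lemma \ref{genpos} with durations close enough to
the present ones. Then only the inserted legs can meet $Z$, and their total
duration is at most $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
The implication (ii)$\Rightarrow$(iii) is trivial, and (iii)$\Rightarrow$(i) is
Theorem \ref{thA}. We prove (i)$\Rightarrow$(ii).

\emph{The residual set.} Fix a countable family of real functions
$a=\chi\otimes b$, called tests, such that every neighborhood of every point of
$\cP$ supports a test which is nonzero at that point. An index
$i=(\cF,O,a_0,\Pi)$ consists of a finite set $\cF$ of tests, a finite union $O$ of
open rational boxes containing their supports, a test $a_0$, and a compact rational
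box $\Pi\subseteq\{a_0\ne0\}$. There are countably many indices.

Let $\cC_i$ be the set of $S\in X_\omega$ which have a
$(\Sigma(S)\setminus O)$-curve $\gamma$ and a point
$(t_*,\gamma(t_*),\eta_*)\in\Pi\cap(\Sigma(S)\setminus O)$. This set is closed, by
the Arzel\`a--Ascoli theorem and the closure principle applied to
$(S,z)\mapsto F_{\Sigma(S)\setminus O}(z)$.

For an integer $k\ge1$, let $\cU_{i,k}$ be the set of $S\in X_\omega$ for which
there are $\la>k$ and $g$ with $\|g\|\le\log\la$ such that $u=u[S,\la,g]$ satisfies
\begin{equation}\label{U}
\|u\|_{a_0}>1,\qquad\|u\|_a<1/k\quad\text{for }a\in\cF .
\end{equation}
This set is open, because $u[S,\la,g]$ depends continuously on $S$ in
$L^2_{\rm loc}$.

Every smooth $S\in\cC_i$ lies in the closure of $\cU_{i,k}$. To see this, apply
Lemma \ref{shadow} with $Z=\bigcup_{a\in\cF}\supp a$ and $T$ large, and then
Proposition \ref{grating}. We get $\|u\|_{a_0}^2>\delta-\eps$ and
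$\|u\|_a^2\le C\eps$ for $a\in\cF$. If $\eps$ is small, $2\delta^{-1/2}u$ satisfies
\eqref{U}. So $S+G_\la\in\cU_{i,k}$ for large $\la$, since
\[
\|G_\la\|_\omega\le\frac C\la+C\sup_{r>0}\frac{\min(r,\la^{-1})}{\omega(r)}
\longrightarrow0 .
\]
Smooth media are dense, so the interior of $\cC_i$ lies in the closure of
$\cU_{i,k}$. Remove from $X_\omega$ the nowhere dense sets $\partial\cC_i$ and
$\partial\cU_{i,k}$, for all $i$ and $k$. On the remaining residual set,
$S\in\cC_i$ implies $S\in\cU_{i,k}$ for every $k$.

\emph{The solution.} Let $S$ be in this set, and let $W\ne\emptyset$ be admissible.
Enumerate the tests supported off $W$, and let $\cF_k$ consist of the first $k$.
Let $a_1,a_2,\dots$ run through the tests which do not vanish identically on $W$,
each one infinitely often. Choose $O_k$ disjoint from $W$ and containing the
supports of $\cF_k$, and choose $\Pi_k\subseteq\{a_k\ne0\}$ meeting $W$. Since $W$
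is admissible, $S\in\cC_i$ for $i=(\cF_k,O_k,a_k,\Pi_k)$.

We therefore find solutions $u_k=u[S,\la_k,g_k]$ with $\la_{k+1}>16\la_k$ and
\[
\sup_t\|u_k(t)\|\le C\log\la_k,\qquad\|u_k\|_{a_k}>1,\qquad
\|u_k\|_a<1/k\quad(a\in\cF_k).
\]
For $\chi\in\Cc$, the part of $\chi u_k$ with $-\tau\notin[\la_k/4,4\la_k]$ is
$O(\la_k^{-\infty})$ in every space $H^r(\R;L^2)$, and these intervals are
disjoint. Hence
\[
u=\sum_k\la_k^{-s}u_k
\]
converges locally in $\cH^{s-1}$ to a solution. By orthogonality, for every test
$a=\chi\otimes b$,
\[
b(D)\chi u\in H^s\iff\sum_k\|u_k\|_a^2<\infty .
\]
The sum converges if $a$ is supported off $W$, and it diverges if $a$ is nonzero
somewhere on $W$. By \eqref{test}, $\WF^s(u)=W$. The wave front set of $u$ contains
no covector with $\tau>0$, so no cancellation occurs in $u+\bar u$, and
$\WF^s(\re u)=W$ as well. For $s>0$ the series converges in energy.
\end{proof}

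\begin{proof}[Proof of Theorem \ref{thB2}]
Necessity follows from Theorem \ref{thA2}. For sufficiency, define $\cC_i$ and the
open sets $\cU_{i,k}$ in $X_\infty$ as above, with $\Sigma_\infty$ in place of
$\Sigma(S)$. Now $\cC_i$ is either empty or all of $X_\infty$. It is enough to show
that $\cU_{i,k}$ is dense in the second case, for then the last part of the
previous proof applies.

Run the stepwise construction of Lemma \ref{shadow} with constant fields
$\eta_j/|\eta_j|^2$, where $\rho_1<|\eta_j|^2<\rho_2$ and the $\eta_j$ are chosen
pairwise non-parallel. It gives a polygon whose lift has positive distance from $Z$
and meets $\{a_0\ne0\}$. By the proof of Lemma \ref{genpos} we may assume that each
vertex is visited only once. Different legs meet in finitely many points.

Given $\rho\in X_\infty$, redefine it in an arbitrarily thin neighborhood of the
polygon. Near the $j$-th leg let it be a smooth function of $\eta_j\cdot x$ with
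values in $(\rho_1,\rho_2)$, equal to $(\rho_1+\rho_2)/2$ near the meeting points
and to $|\eta_j|^2$ outside short intervals around them. In the new medium each leg
belongs to a branch whose phase depends only on $\eta_j\cdot x$. At a vertex the
two slownesses are non-parallel points of one sphere, so the modes are compatible.

Thus the polygon, slightly reparametrized, is a broken ray. As the intervals
shrink, $I_a\to0$ for $a\in\cF$, while $I_{a_0}$ has a positive limit. Proposition
\ref{grating} now gives elements of $\cU_{i,k}$ arbitrarily close to $\rho$. They
take values in $[\rho_1,\rho_2]$ because the gratings are small and lie where the
new medium equals $(\rho_1+\rho_2)/2$.
\end{proof}

The $\Sigma(S)$-curves are the \emph{causal curves} of the medium. In acoustics
they are the Lipschitz curves with $|\gamma'|\le c(\gamma)$. Applying Theorems
\ref{thA} and \ref{thB} with $W=\Sigma(S)\cap\pi^{-1}(K)$ gives the following.

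\begin{corollary}
Let $S$ be as in Theorem \ref{thB} and $s\in\R$. A closed set
$K\subseteq\R^{1+n}$ equals $\Sing^su$ for some solution if and only if it is a
union of graphs of causal curves.
\end{corollary}

\begin{example}\label{ex3}
In acoustics, let $\eta_1,\eta_2$ have length $1/c(x_0)$, and let
$W=\R\times\{x_0\}\times\{\eta_1,\eta_2\}$. This describes a singularity at rest.
If $\eta_2=-\eta_1$, it occurs in a generic medium, at every $x_0$. Otherwise it is
not a wave front set in any medium, continuous or not.

In a generic planar isotropic elastic medium, follow an integral curve of a
continuous field of pressure modes until time $0$. Afterwards either keep this
field, or follow any continuous field of shear modes. The closures of both lifts
are admissible. So the wave front set of a solution for $t<0$ does not determine
its wave front set for $t>0$.
\end{example}

The hypothesis on $\omega$ cannot be weakened, since the singularity at rest is
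impossible for every Lipschitz speed. We show this with the classical
Rellich--Morawetz multiplier.

\begin{proposition}\label{lip}
Let $u$ solve the acoustic system, with $c$ Lipschitz near $x_0$, and let
$s\in\R$. If $\Sing^su\subseteq\R\times\{x_0\}$, then $\Sing^su=\emptyset$.
\end{proposition}

\begin{proof}
We may take $x_0=0$ and $u=(p,q)$ real. Let $\zeta(x)$ be a cutoff supported in
$|x|<\delta$ and equal to $1$ near $0$. Put $h=\zeta J_\eps\Lambda^{s-1}p$. Since
$\nabla p=-\partial_tq$, the functions $f=\rho\,\partial_t^2h-\Delta h$ are bounded
in $L^2_{\rm loc}$ as $\eps\to0$. Let $Yh=x\cdot\nabla h+\frac{n-1}2h$. For a fixed
nonzero $\psi\in\Cc(\R)$, $\psi\ge0$, integration by parts gives
\[
\frac12\int\psi(t)\big((\rho+x\cdot\nabla\rho)(\partial_th)^2+|\nabla h|^2\big)\,dz
=\int(\psi f+\psi'\rho\,\partial_th)\,Yh\,dz .
\]
By Poincar\'e's inequality, $\|Yh(t)\|\le C\delta\|\nabla h(t)\|$. Let $m$ be the
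maximum over $\supp\psi$ of $(\int\rho(\partial_th)^2+|\nabla h|^2\,dx)^{1/2}$. By
the energy estimate, this quantity varies by at most $C_\delta$ on $\supp\psi$. For
small $\delta$ we obtain
\[
(m-C_\delta)_+^2\le C_\delta m+C\delta m^2 ,
\]
so $m$ is bounded uniformly in $\eps$. Hence $\partial_tu\in\cH^{s-1}$, and so
$u\in\cH^s$, near the points $(t,0)$ with $\psi(t)>0$.
\end{proof}

\begin{remark}
The law holds for all the systems of Section 1 and for $s=\infty$. The converse has
been proved only for finite $s$ and under (T) and (C). Condition (T) excludes the
double shear sheet of three-dimensional isotropic elasticity. For measurable speeds
we have characterized only the wave front sets contained in $\Sigma_\infty$. Finally,
genericity is meant in the sense of Baire, and we make no claim about random media.
\end{remark}

\end{document}
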